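\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\cost}{cost}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem{corollaryletter}[theoremletter]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\title{Quantitative orbit equivalence for horocycle maps}
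\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two horocycle maps which are orbit equivalent with $t/\log t$-integrable cocycles are flip-conjugate, and hence come from isometric hyperbolic surfaces. The power of the logarithm is optimal: for every $\theta>1$, all horocycle maps and all rank-one systems are $t/(\log t)^\theta$-integrably orbit equivalent. As a corollary, sub-$L^1$ orbit equivalence follows neither from even Kakutani equivalence nor from $L^p$ orbit equivalence for all $p<1$.
\end{abstract}

\maketitle

\section{Introduction}

By Dye's theorem~\cite{Dye}, the orbits of an aperiodic ergodic probability-measure-preserving (p.m.p.) transformation, viewed as bare sets, say nothing about it. Quantitative orbit equivalence asks how much information returns when one restricts the distortion of time along the orbits.

Let $T$ and $S$ be aperiodic ergodic p.m.p.\ transformations of standard probability spaces $(X,\mu)$ and $(Y,\nu)$. An orbit equivalence is a measure isomorphism $\varphi\colon X\to Y$ carrying $T$-orbits onto $S$-orbits. Its two cocycles are the integer-valued functions determined by
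\[
\varphi(Tx)=S^{c_T(x)}\varphi(x),\qquad \varphi^{-1}(Sy)=T^{c_S(y)}\varphi^{-1}(y).
\]

\begin{definition}[\cite{DKLMT,CJLMT}]
Let $\omega\colon\R_+\to\R_+$ be non-decreasing. We call $\varphi$ \emph{$\omega$-integrable} if $\omega(|c_T|)$ and $\omega(|c_S|)$ are both integrable, and we then call $T$ and $S$ \emph{$\omega$-integrably orbit equivalent}. The choice $\omega(t)=t^p$ gives \emph{$L^p$ orbit equivalence}. Two systems are \emph{sub-$L^1$ orbit equivalent} if they are $\omega$-integrably orbit equivalent whenever $\omega(t)=o(t)$.
\end{definition}

At the level of $L^1$ all the information returns, apart from the direction of time.

\begin{theorem*}[Belinskaya~\cite{Bel}]
If $T$ and $S$ are $L^1$ orbit equivalent, then they are flip-conjugate, that is, $T$ is conjugate to $S$ or to $S^{-1}$.
\end{theorem*}

Below $L^1$, Kerr and Li~\cite{KL} showed that entropy is preserved as long as $\omega$ grows at least logarithmically (see also~\cite{CJLMT}). Carderi, Joseph, Le Ma\^itre and Tessera~\cite{CJLMT} pointed out that no other invariant was known for such sublinear $\omega$, and they proved that Belinskaya's theorem fails for all of these functions. Later results have been on the side of flexibility. After work of Correia~\cite{Cor1,Cor2}, Naryshkin and Petrakos~\cite{NP} proved that all odometers are sub-$L^1$ orbit equivalent. Correia and Petrakos~\cite{CP} extended this to all rank-one systems, and deduced that for every ergodic system and every sublinear $\omega$ there is an $\omega$-integrably orbit equivalent system which is not flip-conjugate to it.

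This leaves open whether sublinear integrability can distinguish any two classical systems of the same entropy. We show that it can, and that on one of the basic families of zero entropy it recovers the system completely. The \emph{horocycle map} of a lattice $\Gamma<\mathrm{PSL}_2(\R)$ is the time-one map of the horocycle flow on $\mathrm{PSL}_2(\R)/\Gamma$. For $\theta\geq0$ put
\[
\omega_\theta(t)=\frac{t}{\log^\theta(e^\theta+t)}.
\]

\begin{theoremletter}\label{thm:A}
Let $T$ be the horocycle map of a lattice $\Gamma$.
\begin{enumerate}
\item If $T$ is $\omega_1$-integrably orbit equivalent to the horocycle map $T'$ of a lattice $\Gamma'$, then $T$ and $T'$ are flip-conjugate, and $\Gamma$ and $\Gamma'$ are conjugate in $\mathrm{PGL}_2(\R)$.
\item $T$ is not $\omega_1$-integrably orbit equivalent to any ergodic system of positive local rank. In particular, it is not sub-$L^1$ orbit equivalent to a rank-one system.
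\end{enumerate}
\end{theoremletter}

Part (1) extends Ratner's isomorphism rigidity theorem~\cite{Rat82}, which we use in the last step of the proof. The closest earlier results concern time changes, which preserve the order of orbits. Ratner~\cite{Rat86} proved rigidity of horocycle flows under time changes satisfying a H\"older-type condition. Lindenstrauss and Wei~\cite{LW} proved rigidity under all integrable time changes for unipotent flows on semisimple quotients, with the necessary exception of the loosely Kronecker flows. Horocycle flows are such exceptions: they are all Kakutani equivalent~\cite{Rat78}. Theorem~\ref{thm:A} therefore needs an obstruction which time changes do not see.

That obstruction is the bijectivity of an orbit equivalence along each orbit. Two nearby horocycles travel together only at slightly different speeds, and a bijection of $\Z$ can imitate a change of speed only by making jumps at many scales. We first prove a quantitative form of Belinskaya's theorem, valid for arbitrary systems (Proposition~\ref{prop:belinskaya}). It says that an $\omega_1$-integrable cocycle is almost an isometry over most ranges of scales. We combine it with the polynomial divergence of horocycles, in the spirit of Ratner's work, to show that the images of two nearby orbit segments follow each other along their whole length. Finally we renormalize by the geodesic flow, as in~\cite{Rat86,LW}, and obtain a conjugacy by compactness.

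One more power of the logarithm, however small, destroys the rigidity. Call $\omega$ a \emph{gauge} if it is non-decreasing, $\omega(0)=0<\omega(1)$, and $\omega(t)/t$ is non-increasing. Every $\omega_\theta$ is a gauge.

\begin{theoremletter}\label{thm:B}
Let $\omega$ be a gauge with $\int_1^\infty\omega(t)t^{-2}\,dt<\infty$. If each of $T$ and $S$ is a horocycle map or a rank-one system, then $T$ and $S$ are $\omega$-integrably orbit equivalent.
\end{theoremletter}

The proof rests on a general criterion for $\omega$-integrable orbit equivalence (Theorem~\ref{thm:equivalence}), which also gives a short proof of the main theorem of~\cite{CP}. Together, the two theorems locate the transition on the logarithmic scale.

\begin{corollaryletter}\label{cor:C}
\leavevmode
\begin{enumerate}
\item The horocycle maps of two lattices which are not conjugate in $\mathrm{PGL}_2(\R)$ are $\omega_\theta$-integrably orbit equivalent if and only if $\theta>1$.
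\item There are continuum many ergodic systems which are pairwise evenly Kakutani equivalent and pairwise $L^p$ orbit equivalent for every $p<1$, and of which no two are sub-$L^1$ orbit equivalent.
\end{enumerate}
\end{corollaryletter}

In the other direction, Correia~\cite{Cor2} showed that $L^p$ orbit equivalence for all $p<1/2$ does not imply even Kakutani equivalence. We do not decide the gauges lying between Theorems~\ref{thm:A} and~\ref{thm:B}, such as $t/(\log t\,\log\log t)$.

Section~\ref{sec:prelim} collects the facts we need about horocycle maps. Theorem~\ref{thm:A} is proved in Section~\ref{sec:rigid}, and Theorem~\ref{thm:B} and Corollary~\ref{cor:C} in Section~\ref{sec:flexible}.

\section{Preliminaries on horocycle maps}\label{sec:prelim}

\begin{notation}
We write $[n]=\{0,\dots,n-1\}$. Throughout, $K=2^{12}$ and $\ell_j=j^{-4}K^j$.
\end{notation}

\textbf{The horocycle flow.} In $G=\mathrm{PSL}_2(\R)$ consider the elements
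\[
u_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad
v_r=\begin{pmatrix}1&0\\r&1\end{pmatrix},\qquad
a_\lambda=\begin{pmatrix}\lambda^{1/2}&0\\0&\lambda^{-1/2}\end{pmatrix},\qquad
b(\lambda,r)=a_\lambda v_r,
\]
and let $U=\{u_t\mid t\in\R\}$. We have $a_\lambda u_ta_\lambda^{-1}=u_{\lambda t}$ and $a_\lambda v_ra_\lambda^{-1}=v_{r/\lambda}$. The map $(w,\lambda,r)\mapsto u_wb(\lambda,r)$ is a diffeomorphism onto an open neighbourhood of the identity. For $rt<1$, a matrix computation gives the shearing identity
\begin{equation}\label{eq:shear}
u_{\lambda t/(1-rt)}\,b(\lambda,r)=b\big(\Theta_t(\lambda,r)\big)\,u_t,\qquad
\Theta_t(\lambda,r)=\Big(\frac{\lambda}{(1-rt)^2},\frac{r}{1-rt}\Big).
\end{equation}

For a lattice $\Gamma$, let $G$ act on the left on $X=G/\Gamma$, with invariant probability measure $\mu$. The horocycle map is $Tx=u_1x$. Fix a right-invariant Riemannian distance $d_G$ with $d_G(u_t,\id)\leq|t|$, and let $d$ be the minimum of $1$ and the induced distance on $X$. Then $d(gx,x)\leq d_G(g,\id)$.

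We use the following standard facts. Each $u_t$ with $t\neq0$ is ergodic. Almost every point has a dense forward $U$-orbit and is fixed by no $u_t$ with $t\neq0$. The set of points fixed by some $g$ with $0<d_G(g,\id)\leq\eps$ has measure $O(\eps)$; for small $\eps$ it lies in the cusps, if there are any. Finally, by Lusin's theorem, if $\varphi$ is a measurable map between two such quotients and $V$ is a neighbourhood of the identity, then
\begin{equation}\label{eq:lusin}
\mu\{x\mid\varphi(gx)\in V\varphi(x)\}\longrightarrow1\qquad\text{as }g\to\id.
\end{equation}

\begin{theorem}[Ratner~\cite{Rat82}; see also~\cite{Wit}]\label{thm:ratner}
If the flows $(u_t)$ on $G/\Gamma$ and on $G/\Gamma'$ are measurably conjugate, then $\Gamma$ and $\Gamma'$ are conjugate in $G$.
\end{theorem}

\textbf{Contacts.} An \emph{$R$-contact} of a pair $(y,y')\in X^2$ is a triple $(w,\lambda,r)$ such that
\[
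y'=u_wb(\lambda,r)y,\qquad |w|\leq R,\qquad \tfrac12\leq\lambda\leq2.
\]
By~\eqref{eq:shear}, the two orbits then travel together for a time of order $1/|r|$, with initial ratio of speeds $\lambda$. The next lemma says that any contact occurring shortly afterwards is a continuation of the first one.

\begin{lemma}\label{lem:separation}
There are sets $Z_j\subset X$ with $\mu(Z_j)=O(j^{-2})$ such that the following holds whenever $j$ is large in terms of $R$. Let $y\notin Z_j$, and let $(w_1,\lambda_1,r_1)$ and $(w_2,\lambda_2,r_2)$ be $R$-contacts of $(y,y')$ and $(u_py,u_{p'}y')$ respectively. If
\[
|r_1|,|r_2|\leq K^{-j},\qquad|\lambda_1-\lambda_2|\leq j^{-2},\qquad|p|,|p'|\leq\ell_j,
\]
then
\[
\Big|p'-\frac{\lambda_1p}{1-r_1p}\Big|\leq2R\qquad\text{and}\qquad\lambda_2=\frac{\lambda_1}{(1-r_1p)^2}.
\]
\end{lemma}

\begin{proof}
The element $g=b(\lambda_1,r_1)^{-1}u_{w_2-w_1-p'}\,b(\lambda_2,r_2)\,u_p$ fixes $y$. Put $L=j^{-2}K^j$. Once $\ell_j\geq R$, the element
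\[
a_L^{-1}ga_L=v_{-Lr_1}\,u_{(w_2-w_1-p')/(\lambda_1L)}\,a_{\lambda_2/\lambda_1}\,v_{Lr_2}\,u_{p/L}
\]
lies within $Cj^{-2}$ of the identity, for a constant $C$ independent of $R$ and $j$. Let $Z_j$ be the set of $y$ such that $a_L^{-1}y$ is fixed by a non-trivial element within $Cj^{-2}$ of the identity. For $y\notin Z_j$ we get $g=\id$, that is, $u_{p'+w_1-w_2}b(\lambda_1,r_1)=b(\lambda_2,r_2)u_p$. Now compare with~\eqref{eq:shear} and use the uniqueness of the coordinates $(w,\lambda,r)$.
\end{proof}

\textbf{Rank one and local rank.} An ergodic system has \emph{positive local rank} if there are $\beta>0$ and Rokhlin towers $\mathcal R_n$, of measure at least $\beta$ and of heights tending to infinity, with the following property: for every measurable $E$, the part of $E$ inside $\mathcal R_n$ differs from a union of levels by a set whose measure tends to $0$. It has \emph{rank one} if, moreover, the measures of the towers can be taken to tend to $1$. All systems of finite rank have positive local rank; see~\cite{Fer}.

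\section{Proof of Theorem~\ref{thm:A}}\label{sec:rigid}

Given an orbit equivalence $\varphi$ from $T$ to $S$, we define $c(x,n)$ by $\varphi(T^nx)=S^{c(x,n)}\varphi(x)$. For almost every $x$, the map $c(x,\cdot)$ is a bijection of $\Z$.

\subsection{Preliminary work on the cocycles}

In this subsection $T$ and $S$ are arbitrary aperiodic ergodic systems.

\begin{proposition}\label{prop:belinskaya}
Let $\varphi$ be an $\omega_1$-integrable orbit equivalence from $T$ to $S$. There are measurable sets $E_j\subset X$, $j\geq1$, such that
\[
\sum_{j\geq1}\frac{\mu(E_j)}{j}<\infty
\]
and the following holds for almost every $x$. If $j\leq k$, $|n|\leq K^k$, and neither $x$ nor $T^nx$ lies in $E_j\cup\dots\cup E_k$, then
\[
\big|\,|c(x,n)|-|n|\,\big|\leq10K^j.
\]
\end{proposition}

\begin{proof}
Identify $X$ with $Y$ through $\varphi$. Each orbit carries two distances $d_T$ and $d_S$, which count steps of $T$ and of $S$. Let $d_\infty=\max(d_T,d_S)$. We picture the orbit of $x$ as the set $\{(n,c(x,n))\mid n\in\Z\}\subset\Z^2$. This set meets each row and each column exactly once, $x$ is the origin, and $d_\infty$ is the sup distance.

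Write $s_j=K^j$, and define two sets:
\begin{itemize}
\item $J_j$ consists of the points $x$ such that one of $T^{\pm1}x$, $S^{\pm1}x$ is at $d_\infty$-distance more than $s_j$ from $x$;
\item $I_j$ consists of the points $x$ whose orbit contains a point $x'$ with $\min(d_T,d_S)(x,x')\leq s_j$ and $d_\infty(x,x')>5s_j$.
\end{itemize}
Since $\sum_{j\,:\,s_j<t}s_j/j=O(\omega_1(t))$, the hypothesis gives
\begin{equation}\label{eq:jumps}
\sum_j\frac{s_j}{j}\,\mu(J_j)<\infty.
\end{equation}
Choose a measurable subset $M_j\subset I_j$ which is maximal among those whose distinct points in a common orbit are at $d_\infty$-distance more than $s_j$. Such a set exists because a locally finite Borel graph has a Borel maximal independent set~\cite{KST}.

\emph{Step 1. If $x\in I_{j+1}$, then the $d_\infty$-ball of radius $6s_{j+1}$ around $x$ either meets $J_j$ or contains at least $K^2/9$ points of $M_j$.}

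Put $s=s_{j+1}$ and $s'=s_j$, and suppose that the ball misses $J_j$. After exchanging and reflecting the axes, we may assume that the first $n>0$ with $|c(x,n)|>5s$ satisfies $n\leq s$ and $c(x,n)>5s$. Up to that time, consecutive ordinates differ by at most $s'$. Hence each of the $5K$ strips
\[
\Z\times[ms',(m+1)s'),\qquad0\leq m<5K,
\]
contains a point of the orbit with abscissa in $[0,s]$. These strips contain $5s$ points of the orbit, of which at most $3s+1\leq 4s$ have abscissa in $[-s,2s]$. As each strip contains $s'$ points, at least $K$ strips also contain a point with abscissa outside $[-s,2s]$.

In such a strip, walk from the first point to the second using $S$ or $S^{-1}$. Until the abscissa leaves $[-s,2s]$, it changes by at most $s'$ at each step. The walk therefore visits at least $K$ squares of the grid of mesh $s'$, all within distance $5s$ of $x$. Moreover, every point of the orbit in this strip lies in $I_j$, because the strip contains two points whose abscissae differ by more than $s>10s'$. We have found points of $I_j$ in $K^2$ distinct squares. Each is within distance $s'$ of a point of $M_j$, and a ball of radius $s'$ meets at most $9$ squares. This proves Step 1.

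\emph{Step 2. The sets $E_j$.} A ball of radius $6s_{j+1}$ contains at most $144$ points of $M_{j+1}$. Double counting with respect to the invariant measure therefore gives
\[
\mu(M_{j+1})\leq144\big(\mu(J_j)+9K^{-2}\mu(M_j)\big).
\]
Since $1296/K<1/2$, it follows that
\[
\frac{s_{j+1}}{j+1}\,\mu(M_{j+1})\leq144K\,\frac{s_j}{j}\,\mu(J_j)+\frac12\cdot\frac{s_j}{j}\,\mu(M_j).
\]
By~\eqref{eq:jumps}, the series $\sum_js_j\mu(M_j)/j$ converges. Let $E_j$ be the set of points within distance $5s_{j+1}$ of $I_j\cup J_j$ for $d_T$ or for $d_S$. Every point of $I_j$ is within $d_\infty$-distance $s_j$ of $M_j$, so $\mu(E_j)=O\big(s_j(\mu(M_j)+\mu(J_j))\big)$. Thus $\sum_j\mu(E_j)/j<\infty$.

\emph{Step 3. Conclusion.} Let $x,x'\notin E_j\cup\dots\cup E_k$ lie in the same orbit. We claim that
\begin{equation}\label{eq:oneside}
d_T(x,x')\leq s_{k+1}\quad\Longrightarrow\quad d_S(x,x')\leq d_T(x,x')+10s_j.
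\end{equation}
We may assume that $x'=T^nx$ with $n>0$. Any integer $m$ between $0$ and $c(x,n)$ lies between $c(x,i)$ and $c(x,i+1)$ for some $i\in[n]$. Put $\delta=\min(i,n-i)$, and let $l\in\{j,\dots,k\}$ be minimal with $\delta\leq5s_{l+1}$. Then $T^ix\notin I_l\cup J_l$. Hence $|m-c(x,i)|\leq s_l$, and the point of the orbit with ordinate $m$ has abscissa within $5s_l$ of $i$. Either $l=j$ or $5s_l<\delta$, so this abscissa lies in $[-5s_j,n+5s_j]$. Distinct values of $m$ give distinct abscissae, which proves~\eqref{eq:oneside}.

If $d_T(x,x')\leq s_k$, then~\eqref{eq:oneside} gives $d_S(x,x')\leq11s_k\leq s_{k+1}$. The construction is symmetric in $T$ and $S$, so we can also apply~\eqref{eq:oneside} with their roles exchanged.
\end{proof}

\subsection{Estimates for the contacts}

We now take two orbit segments of length about $N$ in an arbitrary system, run through them at smoothly related speeds, and look at their images on two horocycles. We show that most close encounters between the images have $|r|<1/N$, and so persist for a time of order $N$.

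\begin{proposition}\label{prop:contacts}
Let $\varphi\colon X_0\to X$ be an $\omega_1$-integrable orbit equivalence from an ergodic system $(X_0,\mu_0,T_0)$ to a horocycle map. Given $A,R\geq1$ and $\eta>0$, there is $\rho\in(0,1)$ such that the following holds for every integer $N\geq1/\rho$.

Let $\sigma\colon[0,N]\to\R$ be a $C^2$ function with
\begin{equation}\label{eq:sigma}
\sigma(0)=0,\qquad\tfrac12\leq\sigma'\leq2,\qquad|\sigma''|\leq\rho/N.
\end{equation}
Let $x,x'$ be random points of $X_0$, with any joint law, such that for all measurable $E\subset X_0$,
\begin{equation}\label{eq:dominated}
\sum_{i=0}^{2N}\Prob(T_0^ix\in E)\leq AN\mu_0(E)\qquad\text{and}\qquad\sum_{i=0}^{2N}\Prob(T_0^ix'\in E)\leq AN\mu_0(E).
\end{equation}
For $i\in[N]$ put $i'=\lfloor\sigma(i)\rfloor$, $y_i=\varphi(T_0^ix)$ and $y'_i=\varphi(T_0^{i'}x')$. Call $i$ \emph{bad} if $(y_i,y'_i)$ has an $R$-contact $(w,\lambda,r)$ with $|r|\leq\rho$ such that
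\[
|r|\geq1/N\qquad\text{or}\qquad|\lambda-\sigma'(i)|\geq1/\log N.
\]
Then the expected number of bad times is at most $\eta N$.
\end{proposition}

\begin{proof}
We take $\rho=K^{-j_0}$ with $j_0$ large. Implicit constants depend only on $\varphi$, $A$ and $R$. The map $i\mapsto i'$ is non-decreasing and at most two-to-one.

For each bad time fix a contact $(w,\lambda,r)$ as in the statement. If $|r|\geq1/N$, define $j$ by $K^{-j-1}<|r|\leq K^{-j}$. Otherwise let $j=\lfloor\log_KN\rfloor$. We call $j$ the \emph{scale} of the bad time. In both cases
\[
j\geq j_0,\qquad K^j\leq N,\qquad|r|\leq K^{-j}.
\]
Since $1/\log N\geq j^{-7}$ in the second case, every bad time is of one of two types:
\begin{itemize}
\item \emph{first type:} $|\lambda-\sigma'(i)|\geq j^{-7}$;
\item \emph{second type:} $|\lambda-\sigma'(i)|<j^{-7}$ and $|r|>K^{-j-1}$.
\end{itemize}

Let $E_l$ and $Z_j$ be the sets from Proposition~\ref{prop:belinskaya} and Lemma~\ref{lem:separation}, and put
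\[
H=\sum_{l\geq\sqrt{j_0}}\frac{\one_{E_l}}{l}.
\]
Discard the times $i$ for which $y_i\in\bigcup_{j\geq j_0}Z_j$, or $H(T_0^ix)\geq1/100$, or $H(T_0^{i'}x')\geq1/100$. By~\eqref{eq:dominated}, the expected number of discarded times is $O\big(N(1/j_0+\int H\,d\mu_0)\big)$, and $\int H\,d\mu_0\to0$ as $j_0\to\infty$. We now count the remaining bad times.

\emph{Times of the first type.} Fix a scale $j$. Put $h=\lceil20\log j\rceil$, and let $\mathcal M$ be the set of multiples of $h+1$ in $[\sqrt j,j/4]$. The ranges $\{m,\dots,m+h\}$, $m\in\mathcal M$, are disjoint, and for large $j$,
\[
\sum_{m\in\mathcal M}\frac1{m+h}\geq\frac{\frac12\log j-O(1)}{h+1}>\frac1{50}.
\]
Since $H(T_0^ix)+H(T_0^{i'}x')<1/50$, each remaining time $i$ admits some $m\in\mathcal M$ with
\begin{equation}\label{eq:quiet}
T_0^ix,\ T_0^{i'}x'\notin E_m\cup\dots\cup E_{m+h}.
\end{equation}
Fix $m$ as well, and put $D=K^{m+h}/4\leq K^{j/3}$. Cut $[N]$ into $O(N/D)$ intervals of length at most $D$, and cut $[\frac12,2]$ into $O(j^2)$ intervals of length at most $j^{-2}$.

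Let $i_1<i_2$ be two times of the first type and of scale $j$ satisfying~\eqref{eq:quiet}. Suppose that they lie in the same interval, and that the parameters $\lambda_1,\lambda_2$ of their contacts also lie in the same interval. Put $n=i_2-i_1$ and $n'=i_2'-i_1'$. Then $n,n'\leq K^{m+h}$, and $n'=\sigma'(i_1)n+O(1)$ because $D^2\leq N$. We have $y_{i_2}=u_py_{i_1}$ and $y'_{i_2}=u_{p'}y'_{i_1}$ with $p=c(T_0^{i_1}x,n)$ and $p'=c(T_0^{i_1'}x',n')$. Proposition~\ref{prop:belinskaya} gives
\[
|p|=n+O(K^m),\qquad|p'|=\sigma'(i_1)n+O(K^m).
\]
In particular $|p|,|p'|=O(K^{j/3})$, so Lemma~\ref{lem:separation} applies. As $|r_1|p^2=O(1)$, it gives $p'=\lambda_1p+O(1)$. Hence $|\lambda_1-\sigma'(i_1)|\,n=O(K^m)$, and so $n=O(j^7K^m)$.

The number of times counted for the pair $(j,m)$ is therefore
\[
O\Big(\frac ND\cdot j^2\cdot j^7K^m\Big)=O(Nj^9K^{-h})=O(Nj^{-11}).
\]
Summing over $m\leq j$ and $j\geq j_0$ gives $O(N/j_0)$.

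\emph{Times of the second type.} Fix a scale $j$ and consider the path
\[
\gamma(i)=\big(i,\,c(x,i),\,c(x',i')\big)\in\Z^3,\qquad i\in[N].
\]
Going from left to right, cut $[N]$ into maximal intervals on which the $\ell^1$-length of $\gamma$ is at most $\ell_j$. The number $Q$ of these intervals satisfies
\[
Q\leq1+\sum_{i<N-1}\min\Big(1,\frac{\|\gamma(i+1)-\gamma(i)\|_1}{\ell_j}\Big).
\]
Since $\omega_1$ is a gauge, it is subadditive and $\min(1,t/\ell_j)\leq\omega_1(t)/\omega_1(\ell_j)$. The integrability of the cocycle and~\eqref{eq:dominated} thus yield
\[
\E Q\leq1+O\big(N/\omega_1(\ell_j)\big)=O(Nj^5K^{-j}).
\]
Let $I$ be one of the intervals, and let $i_1,i_2\in I$ be times of the second type and of scale $j$. Define $p,p'$ as before, so that $|p|,|p'|\leq\ell_j$. Since $|I|\leq\ell_j+1$ and $K^j\leq N$,
\[
|\lambda_1-\lambda_2|\leq2j^{-7}+\rho|I|/N\leq j^{-2}.
\]
By Lemma~\ref{lem:separation}, $\lambda_2=\lambda_1(1-r_1p)^{-2}$. As $|r_1p|\leq j^{-4}$, this gives
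\[
|\lambda_1-\lambda_2|\geq\tfrac12|r_1p|\geq\tfrac12K^{-j-1}|p|.
\]
Now $p=c(x,i_2)-c(x,i_1)$ and $c(x,\cdot)$ is injective. So $I$ contains $O(K^jj^{-7}+\rho K^j|I|/N)$ times of the second type and of scale $j$. Summing over $I$, their expected number is $O(Nj^{-2}+\rho K^j)$. Summing over $j_0\leq j\leq\log_KN$ gives $O(N/j_0+\rho N)$.

All three contributions are less than $\eta N/3$ once $j_0$ is large enough.
\end{proof}

\subsection{Renormalization}

In this subsection $\varphi\colon X\to X'$ is an $\omega_1$-integrable orbit equivalence between two horocycle maps. If $x$ and $x'$ both have law $\mu$, then~\eqref{eq:dominated} holds with $A=3$.

By definition, $\varphi$ respects only the orbits of the time-one map. We first show that it respects the orbits of the flow.

\begin{lemma}\label{lem:flow}
The cocycle $c$ extends to a measurable real-valued function on $X\times\R$ such that, for every $t\in\R$ and almost every $x$,
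\[
\varphi(u_tx)=u_{c(x,t)}\varphi(x).
\]
Moreover, $\sup_{|t|\leq1}\mu\{|c(\cdot,t)|>R\}\to0$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Let $\rho$ be given by Proposition~\ref{prop:contacts} for $A=3$, $R=1$ and $\eta=1/4$. Let $x$ have law $\mu$, and take $x'=u_tx$ and $\sigma=\id$. Every pair $(y_i,y_i')$ then has the same law as $(\varphi(x),\varphi(u_tx))$. Letting $N\to\infty$, we see that this pair has a $1$-contact with $|r|\leq\rho$ and $(\lambda,r)\neq(1,0)$ with probability at most $1/4$. If $t$ is small, then by~\eqref{eq:lusin} it has a $1$-contact with $|r|\leq\rho$ with probability at least $1/2$. So the set $\{x\mid\varphi(u_tx)\in U\varphi(x)\}$ has positive measure. It is $T$-invariant, hence conull.

The values of $t$ for which this set is conull form a group containing a neighbourhood of $0$, so they fill $\R$. The function $c$ is uniquely determined because $U$ acts freely almost everywhere. Finally, averaging the identity $c(x,t)=c(x,s)+c(u_sx,t-s)$ over $s\in[0,1]$ gives, for $|t|\leq1$,
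\[
\mu\{|c(\cdot,t)|>R\}\leq2\int_{-2}^{2}\mu\{|c(\cdot,s)|>R/2\}\,ds.
\]
The right-hand side tends to $0$ as $R\to\infty$.
\end{proof}

For $L\geq1$ consider the measure isomorphism $\varphi_L=a_L^{-1}\circ\varphi\circ a_L$. It satisfies
\begin{equation}\label{eq:rescaled}
\varphi_L(u_tx)=u_{c(a_Lx,Lt)/L}\,\varphi_L(x).
\end{equation}

\begin{lemma}\label{lem:goodscales}
There is an infinite set $\mathcal L$ of powers of $K$ such that for every $t\in\R$,
\[
|c(\cdot,Lt)|/L\longrightarrow|t|\qquad\text{in measure as }L\to\infty\text{ in }\mathcal L,
\]
and the same holds for the cocycle of $\varphi^{-1}$.
\end{lemma}

\begin{proof}
Let $E_l$ and $E'_l$ be given by Proposition~\ref{prop:belinskaya} for $\varphi$ and $\varphi^{-1}$. For each $m$ put $\eps_m(k)=\sum_{|l-k|\leq m}(\mu(E_l)+\mu(E'_l))$. Then $\sum_k\eps_m(k)/k<\infty$, so $\liminf_k\eps_m(k)=0$. Since $\eps_m$ increases with $m$, there is a sequence of values of $k$ along which $\eps_m(k)\to0$ for every $m$. Let $\mathcal L$ consist of the corresponding numbers $L=K^k$.

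If $K^m\geq|t|+1$ and $n=\lfloor Lt\rfloor$, then $\big||c(x,n)|-|n|\big|\leq10K^{-m}L$ outside a set of measure $2\eps_m(k)$. The difference $c(x,Lt)-c(x,n)$ is bounded in probability by Lemma~\ref{lem:flow}. Now let $L\to\infty$ and then $m\to\infty$.
\end{proof}

We measure the continuity of $\varphi_L$ by
\[
\Delta_L(g)=\int_Xd\big(\varphi_L(gx),\varphi_L(x)\big)\,d\mu(x),\qquad g\in G.
\]
Note that $\Delta_L(gg')\leq\Delta_L(g)+\Delta_L(g')$.

\begin{lemma}\label{lem:mollify}
For every $\eps>0$ there is an absolutely continuous probability measure $m$ on $G$ such that $\limsup_{L\in\mathcal L}\int\Delta_L\,dm\leq\eps$.
\end{lemma}

\begin{proof}
Let $M\geq2$ be an integer and $\eta=1/M$. The implicit constants below do not depend on $\eta$. By Lemma~\ref{lem:flow}, choose $R$ with $\mu\{|c(\cdot,t)|>R-1\}\leq\eta$ for all $|t|\leq1$. Let $\rho$ be given by Proposition~\ref{prop:contacts} for $A=3$, $R$ and $\eta$. Put
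\[
W_\delta=\{(\lambda,r)\mid|\lambda-1|\leq\delta,\ |r|\leq\delta^2\}.
\]
Choose $\delta$ so small that the following hold for all $t\in[0,M]$ and all $L\geq1$.
\begin{enumerate}[label=(\roman*)]
\item $\Theta_t(W_\delta)\supset W_{\delta/2}$, and the Jacobian of $\Theta_t$ is at most $2$ on $W_\delta$.
\item For $(\lambda,r)\in W_\delta$, the function $\sigma(s)=\lambda s/(1-rs/L)$ satisfies~\eqref{eq:sigma} with $N=ML$.
\item For $(\lambda,r)\in\Theta_t(W_\delta)$ and all $x$ outside a set of measure $\eta$, we can write $\varphi(b(\lambda,r/L)x)=u_wb(\lambda',r')\varphi(x)$ with $|w|\leq\eta$, $|\lambda'-1|\leq\eta$ and $|r'|\leq\rho$.
\end{enumerate}
The first two are direct computations, and the third follows from~\eqref{eq:lusin}.

Fix $(\lambda,r)\in W_\delta$ and a large $L\in\mathcal L$. We apply Proposition~\ref{prop:contacts} with $N=ML$, with $\sigma$ as in (ii), with $x$ of law $\mu$, and with $x'=b(\lambda,r/L)x$. Put $(\lambda_i,r_i)=\Theta_{i/L}(\lambda,r)$. By~\eqref{eq:shear},
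\[
u_{\sigma(i)}x'=b(\lambda_i,r_i/L)\,u_ix.
\]
So for each $i$, with probability at least $1-2\eta$, we have both
\[
\varphi(u_{\sigma(i)}x')=u_wb(\lambda',r')\,y_i\qquad\text{and}\qquad y_i'=u_{w'}\varphi(u_{\sigma(i)}x'),
\]
where $w,\lambda',r'$ are as in (iii) and $|w'|\leq R-1$. In that case $(w+w',\lambda',r')$ is an $R$-contact of $(y_i,y_i')$. If in addition $i$ is not bad, then $L|r'|<L/N=\eta$. The point $z=a_L^{-1}u_ix$, which has law $\mu$, then satisfies
\[
\varphi_L\big(b(\lambda_i,r_i)z\big)=u_{w/L}\,b(\lambda',Lr')\,\varphi_L(z),
\]
and this point is within $O(\eta)$ of $\varphi_L(z)$. We conclude that
\[
\frac1N\sum_{i\in[N]}\Delta_L\big(b(\Theta_{i/L}(\lambda,r))\big)=O(\eta).
\]
Average over $(\lambda,r)\in W_\delta$. By (i), and since $W_\delta$ has $8$ times the area of $W_{\delta/2}$, the mean of $\Delta_L\circ b$ over $W_{\delta/2}$ is $O(\eta)$.

By~\eqref{eq:rescaled} and Lemma~\ref{lem:goodscales}, we also have $\limsup_{L\in\mathcal L}\Delta_L(u_t)\leq|t|$. Let $m$ be the law of $u_tb(\lambda,r)$, where $(t,\lambda,r)$ is uniform in $[0,\eta]\times W_{\delta/2}$. Then $\limsup_{L\in\mathcal L}\int\Delta_L\,dm=O(\eta)$.
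\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}

\begin{proof}[Proof of part (1)]
We keep the notation of the previous subsection. For $m$ as in Lemma~\ref{lem:mollify} and $F\in L^\infty(X)$, put $(m*F)(x)=\int F(gx)\,dm(g)$. Since $m$ is absolutely continuous, the functions $m*F$ with $\|F\|_\infty\leq1$ form a bounded equicontinuous family. This family is precompact in $L^1(X)$. If $f$ is a bounded $1$-Lipschitz function on $X'$, then
\[
\|f\circ\varphi_L-m*(f\circ\varphi_L)\|_1\leq\int\Delta_L\,dm.
\]
By Lemma~\ref{lem:mollify}, the set $\{f\circ\varphi_L\mid L\in\mathcal L\}$ is therefore totally bounded in $L^1$, and hence in $L^2$. The same argument applies to $\varphi^{-1}$.

Along a subsequence of $\mathcal L$, the unitary operators $f\mapsto f\circ\varphi_L$ and their inverses thus converge strongly. The limit is unitary and is multiplicative on bounded functions. It is therefore induced by a measure isomorphism $\psi\colon X\to X'$, and $\varphi_L\to\psi$ in measure along the subsequence.

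Fix $t\neq0$. By~\eqref{eq:rescaled} and Lemma~\ref{lem:goodscales}, almost everywhere
\[
\psi(u_tx)=u_{\kappa(x,t)}\psi(x)\qquad\text{with}\qquad|\kappa(x,t)|=|t|.
\]
The identity $\kappa(x,2t)=\kappa(x,t)+\kappa(u_tx,t)$ forces $\kappa(u_tx,t)=\kappa(x,t)$. By ergodicity, $\kappa(\cdot,t)$ is a constant $\kappa(t)$. The function $\kappa$ is additive and satisfies $|\kappa(t)|=|t|$. So either $\psi\circ u_t=u_t\circ\psi$ for all $t$, or $\psi\circ u_t=u_{-t}\circ\psi$ for all $t$. In particular, $T$ and $T'$ are flip-conjugate.

In the first case Theorem~\ref{thm:ratner} shows that the lattices are conjugate in $G$. In the second case we first apply the automorphism of $G$ given by conjugation by $\mathrm{diag}(1,-1)$, which sends $u_t$ to $u_{-t}$.
\end{proof}

\begin{proof}[Proof of part (2)]
Suppose that $\varphi\colon X_0\to X$ is an $\omega_1$-integrable orbit equivalence from a system of positive local rank, with constant $\beta$. Take one of its towers, with base $B$ and height $N$. Let $x,x'$ be independent and uniformly distributed in $B$. Then~\eqref{eq:dominated} holds with $A=3/\beta$. Let $\rho$ be given by Proposition~\ref{prop:contacts} for this $A$, for $R=1$ and for $\eta=1/4$. Take $\sigma=\id$, and let $i$ be uniform in $[N]$ and independent of $(x,x')$.

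Fix $0<\eps\leq\min(\rho,1/2)$. Cover most of $X$ by finitely many disjoint sets of small diameter, and approximate their preimages by unions of levels. The points $T_0^ix$ and $T_0^ix'$ lie in the same level. So, far enough along the sequence of towers, with probability at least $3/4$ we have $y'_i=u_wb(\lambda,r)y_i$ with $|w|,|\lambda-1|,|r|\leq\eps$. By Proposition~\ref{prop:contacts}, with probability at least $1/2$ this holds with
\[
|w|\leq\eps,\qquad|\lambda-1|\leq\eps,\qquad|r|<1/N.
\]
The pairs admitting such a contact form a set of $\mu\times\mu$-measure $O(\eps^2/N)$. On the other hand, the sets $T_0^iB\times T_0^iB$ are disjoint, so the law of $(y_i,y'_i)$ has density at most $1/(N\mu_0(B)^2)\leq N/\beta^2$ with respect to $\mu\times\mu$. Hence $1/2=O(\eps^2/\beta^2)$, which is false for small $\eps$.
\end{proof}

\section{Optimality of Theorem~\ref{thm:A}}\label{sec:flexible}

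Throughout this section $\omega$ is a gauge, and so is subadditive. Each system is a homeomorphism of a Polish space with a compatible distance $d\leq1$ and an aperiodic ergodic invariant probability measure. Every aperiodic ergodic system has a model of this kind, for instance a shift on $[0,1]^\Z$.

\subsection{The cost of a permutation}

For a permutation $\tau$ of $\Z$ put
\[
g_\tau(i)=\omega\big(|\tau(i+1)-\tau(i)-1|\big)+\omega\big(|\tau^{-1}(i+1)-\tau^{-1}(i)-1|\big),\qquad\|\tau\|=\sum_{i\in\Z}g_\tau(i).
\]
Thus $\|\tau\|$ charges the increments of the displacement functions $\tau-\id$ and $\tau^{-1}-\id$. A permutation of an interval is always extended by the identity. Notice that $\tau-\id$ has at most $\|\tau\|/\omega(1)$ non-zero increments. We need three further properties.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} If $\tau$ permutes an interval of length $n$ by translating $k$ subintervals, then $\|\tau\|\leq2(k+1)\omega(n)$. In particular, a cyclic rotation of the interval costs at most $6\omega(n)$.
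\item\label{P2} If $\tau$ is a translation on each interval $I$ of a disjoint family, and $\beta_I$ permutes $I$, then $\|\tau\circ\prod_I\beta_I\|\leq\|\tau\|+\sum_I\|\beta_I\|$.
\item\label{P3} If $|\tau-\id|\leq M$, then $\|\beta\circ\tau\|\leq\|\tau\|+C_M\|\beta\|$ for every $\beta$, where $C_M$ depends only on $M$ and $\omega$.
\end{enumerate}
Property~\ref{P1} is immediate. In~\ref{P2} the displacement functions add up, after translating those of the $\beta_I^{-1}$. For~\ref{P3}, write
\[
\beta\tau-\id=(\tau-\id)+(\beta-\id)\circ\tau,\qquad(\beta\tau)^{-1}-\id=(\beta^{-1}-\id)+(\tau^{-1}-\id)\circ\beta^{-1}.
\]
The increment of $(\beta-\id)\circ\tau$ at $i$ is, up to sign, a sum of increments of $\beta-\id$ at places within $M+1$ of $i$. The increments of $(\tau^{-1}-\id)\circ\beta^{-1}$ are increments of $\tau^{-1}-\id$ at distinct places, with at most $\|\beta\|/\omega(1)$ exceptions, each of size at most $2M$. This proves~\ref{P3}.

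The following is an analogue of the $\bar f$-distance of Kakutani equivalence theory~\cite{Kat,ORW}. For $x,y\in X$ let
\[
D_n(x,y)=\min_{\tau\in\mathrm{Sym}([n])}\Big(\|\tau\|+\sum_{i\in[n]}d(T^ix,T^{\tau(i)}y)\Big).
\]
Taking $\tau=\id$ shows that $D_n\leq n$.

\begin{definition}
Let $\kappa(T)\in[0,1]$ be the infimum of the numbers $\kappa\geq0$ with the following property: for every $\eps>0$ there are $m\geq1$ and a Borel set $E$ with $\mu(E)<\eps$ such that $D_m(x,y)\leq\kappa m$ for all $x,y\notin E$. We say that $T$ is \emph{$\omega$-standard} if $\kappa(T)=0$.
\end{definition}

If $\kappa$, $m$ and $E$ are as in the definition, then for all $n$, $x$ and $y$,
\begin{equation}\label{eq:average}
D_n(x,y)\leq\kappa n+2m+\sum_{i\in[n]}\big(\one_E(T^ix)+\one_E(T^iy)\big).
\end{equation}
Indeed, cut $[n]$ at the integers in one residue class modulo $m$ and apply~\ref{P2}. A full block starting at $i$ contributes at most $\kappa m+m(\one_E(T^ix)+\one_E(T^iy))$, and the two ends contribute at most $2m$. Then average over the residue class.

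\subsection{An equivalence theorem}

\begin{theorem}\label{thm:equivalence}
Any two $\omega$-standard systems $(X,\mu,T)$ and $(Y,\nu,S)$ are $\omega$-integrably orbit equivalent.
\end{theorem}

The proof is a category argument on a space of joinings. This method goes back to Burton and Rothstein~\cite{BR}, and the statement is in the spirit of Rudolph's restricted orbit equivalence~\cite{Rud}.

\begin{proof}
\emph{Step 1. The space of couplings.} Let $\Sigma$ be the Polish space of permutations of $\Z$ fixing $0$, with the compatible distance $\sum_k2^{-|k|}\one_{\pi(k)\neq\pi'(k)}$. Let $\Omega=X\times Y\times\Sigma$, with the sum distance $d_\Omega$ and the projections $p_X$ and $p_Y$. For any permutation $\tau$ of $\Z$ put
\[
[x,y,\tau]_i=\big(T^ix,\ S^{\tau(i)}y,\ \tau(i+\cdot)-\tau(i)\big)\in\Omega.
\]
The formulas $\tilde T(x,y,\pi)=[x,y,\pi]_1$ and $\tilde S(x,y,\pi)=[x,y,\pi]_{\pi^{-1}(1)}$ define two homeomorphisms of $\Omega$ with the same orbits. They satisfy $p_X\tilde T=Tp_X$ and $p_Y\tilde S=Sp_Y$. For a probability measure $\xi$ on $\Omega$, let $\cost(\xi)=\int g_\pi(0)\,d\xi$. This is a lower semicontinuous function of $\xi$ in the weak topology.

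Call a random triple $(x,y,\tau)$ \emph{elementary} if:
\begin{itemize}
\item $x$ and $y$ have laws $\mu$ and $\nu$;
\item its law is invariant under $(x,y,\tau)\mapsto(Tx,Sy,\tau(\cdot+1)-1)$;
\item for some constant $M$, almost surely $\Z$ is a disjoint union of $\tau$-invariant intervals of length at most $M$.
\end{itemize}
We then also call the law $\xi$ of $[x,y,\tau]_0$ elementary. It is $\tilde T$-invariant. Splitting according to the value of $\tau(0)$ and using invariance, we see that $\xi$ is also the law of $[x,y,\tau]_{\tau^{-1}(0)}$. Hence $\xi$ has marginals $\mu$ and $\nu$, and $\cost(\xi)=\E g_\tau(0)$. It also follows that the class of elementary measures is symmetric under exchanging the two systems and inverting the permutation.

Let $\mathcal C$ be the weak closure of the set of elementary measures of cost less than $1$. It is a Polish space. It is non-empty, as one sees by taking $x,y$ independent and $\tau=\id$. Its elements are $\tilde T$-invariant, have marginals $\mu$ and $\nu$, and have cost at most $1$.

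For $\eta>0$, let $\mathcal U_\eta$ be the set of $\xi\in\mathcal C$ such that, for some Borel map $\Phi\colon X\to\Omega$,
\[
\int d_\Omega\big(z,\Phi(p_Xz)\big)\,d\xi(z)<\eta.
\]
All elements of $\mathcal C$ have the same marginal on $X$. By Lusin's theorem, the integral is therefore continuous in $\xi$ for each $\Phi$, and so $\mathcal U_\eta$ is open.

\emph{Step 2. $\mathcal U_\eta$ is dense.} Let $\xi$ be elementary with $\cost(\xi)<1$, arising from a triple $(x,y,\tau)$ with constant $M$. Let $\eps>0$. Since $S$ is $\omega$-standard, there are $m$ and $E\subset Y$ with $\nu(E)<\eps$ such that~\eqref{eq:average} holds for $S$ with $\kappa=\eps$. Choose a Rokhlin tower for $T$ with base $B$, height $n\geq m/\eps$ and measure greater than $1-\eps$.

Let $\tau^{(n)}\in\mathrm{Sym}([n])$ agree with $\tau$ on the longest $\tau$-invariant subinterval of $[n]$, and with the identity elsewhere. It agrees with $\tau$ on $[n]$ except within $M$ of the ends. Conditionally on $x\in B$, the law of $(x,(y,\tau^{(n)}))$ is a coupling whose first marginal $\mu_B$ has no atoms. Such a coupling is a weak limit of couplings which have the same marginals and are carried by graphs. So we may choose a Borel map $x\mapsto(y_x,\tau_x)$ on $B$ with two properties:
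\begin{itemize}
\item under $\mu_B$, the pair $(y_x,\tau_x)$ has exactly the conditional law of $(y,\tau^{(n)})$;
\item the law of $(x,y_x,\tau_x)$ is as close as we wish to the conditional law of $(x,y,\tau^{(n)})$.
\end{itemize}
Put $\Phi(T^ix)=[x,y_x,\tau_x]_i$ for $x\in B$ and $i\in[n]$, and let $\Phi$ be constant outside the tower. The restriction of $\xi$ to $p_X^{-1}(T^iB)$ is the distribution of $[x,y,\tau]_i$ on the event $\{x\in B\}$. Hence, with sufficiently close approximations, $\Phi_*\mu\to\xi$ as $\eps\to0$.

We now build a new elementary triple $(x,y',\tau')$, in which $x$ and $y'$ are independent. For $x\in B$, let $\beta\in\mathrm{Sym}([n])$ be the lexicographically first permutation attaining $D_n(y_x,y')$, and let $\tau'=\beta\circ\tau_x$ on $[n]$. Extend this rule equivariantly to every passage of the orbit of $x$ through the tower, and let $\tau'$ be the identity at all other times. Let $\xi'$ be the resulting elementary measure.

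By invariance of the original triple,
\[
\mu(B)\int_B\sum_{i\in[n]}\one_E(S^iy_x)\,d\mu_B=\sum_{i\in[n]}\Prob(x\in T^iB,\ y\in E)\leq\nu(E).
\]
So~\eqref{eq:average} gives
\begin{equation}\label{eq:cheap}
\mu(B)\iint D_n(y_x,y')\,d\mu_B(x)\,d\nu(y')\leq5\eps.
\end{equation}
In the same way, $\mu(B)\int\|\tau_x\|\,d\mu_B\leq\cost(\xi)+O_M(1/n)$. By subadditivity and~\ref{P3},
\[
\cost(\xi')\leq\cost(\xi)+O_M(1/n)+5C_M\eps,
\]
which is less than $1$ for small $\eps$. Thus $\xi'\in\mathcal C$.

Finally, compare $[x,y',\tau']_i$ with $\Phi(T^ix)$ for $x\in B$ and $i\in[n]$. Their first coordinates are equal. The distances between their second coordinates add up to at most $D_n(y_x,y')$. Their third coordinates agree on $[-k,k]$, unless $i$ is within $k$ of an end of $[n]$ or $\beta-\id$ has a non-zero increment within $k+M$ of $i$. By~\eqref{eq:cheap},
\[
\int d_\Omega\big(z,\Phi(p_Xz)\big)\,d\xi'(z)\longrightarrow0\qquad\text{as }\eps\to0.
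\]
Hence $\xi'\in\mathcal U_\eta$ for small $\eps$, and $\xi'\to\xi$. This proves Step 2.

\emph{Step 3. Conclusion.} By symmetry, the analogous sets defined with $p_Y$ are also open and dense. By Baire's theorem, some $\xi\in\mathcal C$ lies in all these sets for $\eta=1,\frac12,\frac13,\dots$. For this $\xi$, the point $z\in\Omega$ is almost surely a function of $p_Xz$, and also a function of $p_Yz$. So $p_X$ and $p_Y$ are measure isomorphisms, and $\varphi=p_Y\circ p_X^{-1}$ is an orbit equivalence with cocycles $\pi(1)$ and $\pi^{-1}(1)$. These are $\omega$-integrable because $\cost(\xi)\leq1$.
\end{proof}

\subsection{Rank-one systems}

\begin{lemma}\label{lem:rankone}
If $\omega(t)=o(t)$, then every rank-one system is $\omega$-standard.
\end{lemma}

\begin{proof}
Let $\eps>0$. By the definition of rank one, there are arbitrarily high towers, say of height $h$, and points $z_0,\dots,z_{h-1}$ with the following property. The function $f$ which equals $d(\cdot,z_l)$ on the $l$-th level and $1$ outside the tower has integral less than $\eps^2$. By Markov's inequality, $\sum_{i\in[h]}f(T^ix)\leq\eps h$ outside a set $E$ of measure less than $\eps$.

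An orbit segment of length $h$ visits each level at most once, and it spends at most two intervals of time in the tower. So there is an exchange $\alpha_x$ of at most three subintervals of $[h]$ such that $\alpha_x(i)$ is the level of $T^ix$ whenever this point is in the tower. The permutation $\tau=\alpha_y^{-1}\alpha_x$ translates at most five subintervals and satisfies $d(T^ix,T^{\tau(i)}y)\leq f(T^ix)+f(T^{\tau(i)}y)$. By~\ref{P1}, $D_h(x,y)\leq12\omega(h)+2\eps h$ for all $x,y\notin E$.
\end{proof}

\begin{remark}
Every sublinear function is eventually dominated by a concave sublinear gauge (see the proof of~\cite[Lemma~2.12]{CJLMT}). So Theorem~\ref{thm:equivalence} and Lemma~\ref{lem:rankone} recover the theorem of Correia and Petrakos~\cite{CP} that all rank-one systems are sub-$L^1$ orbit equivalent.
\end{remark}

\subsection{Horocycle maps}

Let $T$ be a horocycle map on $X$, and assume that $\int_1^\infty\omega(t)t^{-2}\,dt<\infty$. Equivalently,
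\begin{equation}\label{eq:dini}
\sum_{m\geq0}\frac{\omega(2^m)}{2^m}<\infty.
\end{equation}
As in Ratner's proof that horocycle flows are loosely Bernoulli~\cite{Rat78}, we match two orbits along stretches on which they travel together. The new difficulty is that the difference of speeds has to be absorbed by a permutation of small cost. We first find suitable stretches, and then correct the speeds one dyadic scale at a time.

\begin{lemma}\label{lem:tangency}
There are a set $Q\subset X$ with $\mu(Q)>9/10$ and a constant $C_0\geq1$ such that, for all $n>0$ and all $x,y\in a_nQ$, we have $u_{p'}y=v_ru_px$ for some $p,p'\in[n/4,3n/4]$ and $r\in[1/n,C_0/n]$.
\end{lemma}

\begin{proof}
The set $V=\{u_{-t'}v_ru_t\mid 0<t,t'<1,\ 1<r<2\}$ is open in $G$. Let $Q_0$ be a compact set of measure greater than $9/10$ whose points have dense forward $U$-orbits. For each $(x,y)\in Q_0^2$ there is $s\geq0$ with $u_sy\in Vx$, and this condition is open in $(x,y)$. By compactness there is $L\geq1$ such that all $x,y\in Q_0$ satisfy $u_{p'}y=v_ru_px$ for some $p,p'\in[0,L]$ and $r\in[1,2]$. Take $Q=u_{-1/4}a_{2L}^{-1}Q_0$ and $C_0=4L$. This gives the case $n=1$, and the general case follows by applying $a_n$.
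\end{proof}

\begin{lemma}\label{lem:drift}
Let $0<\eta\leq1/10$ and $\eps>0$. The following holds whenever $n$ is a sufficiently large power of $2$. Suppose that $u_{p'}y=v_ru_px$, where
\[
0\leq p\leq n,\qquad|p'-p|\leq\frac n2,\qquad n^{-3/2}\leq r\leq\frac{\eta}{100\,n\log_2n}.
\]
Then there are $\tau\in\mathrm{Sym}([n])$ with $\|\tau\|\leq\eps n$ and a union $F\subset[n]$ of at most $\eps n$ intervals such that
\[
|F|\geq\eta n/4\qquad\text{and}\qquad d(T^ix,T^{\tau(i)}y)\leq2\eta\quad\text{for all }i\in F.
\]
\end{lemma}

\begin{proof}
Put
\[
\delta(t)=p'-p+\frac{r(t-p)^2}{1-r(t-p)},\qquad0\leq t\leq n.
\]
By~\eqref{eq:shear}, $d(u_tx,u_{t+\delta(t)}y)$ tends to $0$ uniformly as $n\to\infty$. We have $|\delta'|\leq\gamma\coloneqq3\eta/(100\log_2n)$, and $\delta''$ is comparable to $r$. By~\eqref{eq:dini}, we can fix a power of two $\ell\geq\max(100/\eta,1/\eps)$, independent of $n$, with $6\sum_{2^m\geq\ell}\omega(2^m)/2^m\leq\eps$.

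For a dyadic interval $I\subset[n]$, let $s_I$ be an integer nearest to $\delta(\min I)$. We descend from length $n$ to length $\ell$, modifying a permutation of $[n]$ as we go. At each stage, every dyadic interval $I$ of the current length has a (possibly empty) subinterval $I^*$ on which the permutation is the translation by $s_I$.

We start with the cyclic rotation of $[n]$ by $s_{[n]}$, for which $|[n]^*|\geq n/2-\gamma n-1\geq2n/5$. If $J$ is one half of $I$, we precompose with the cyclic rotation of $J\cap I^*$ by $s_J-s_I$, and we let $J^*$ be the part of $J\cap I^*$ which does not wrap around. This loses at most $|s_J-s_I|\leq1+\gamma|J|$ points. Over the whole process, the number of points lost from $[n]^*$ is at most
\[
\frac{2n}{\ell}+\gamma n\log_2n\leq\frac{\eta n}{20}.
\]
By~\ref{P1} and~\ref{P2}, the final permutation $\tau$ satisfies $\|\tau\|\leq6n\sum_{2^m\geq\ell}\omega(2^m)/2^m\leq\eps n$.

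Let $F$ be the union of the sets $J^*$ with $|J|=\ell$ and $|\delta(\min J)-s_J|\leq\eta$. It consists of at most $n/\ell\leq\eps n$ intervals. For $i\in F$ we have $|\tau(i)-i-\delta(i)|\leq\eta+\gamma\ell$, so $d(T^ix,T^{\tau(i)}y)\leq2\eta$ when $n$ is large.

It remains to bound $|F|$ from below. By van der Corput's second derivative test~\cite[Theorem~2.2]{GK}, for each integer $k\neq0$,
\[
\sum_{i\in[n]^*}\exp\big(2\pi\sqrt{-1}\,k\,\delta(i)\big)=O_k\big(nr^{1/2}+r^{-1/2}\big)=o(n).
\]
So the numbers $\delta(i)$, $i\in[n]^*$, become equidistributed modulo $1$, uniformly in the data. For large $n$, at least $\eta n/3$ of them lie within $\eta/2$ of an integer. Since $\gamma\ell\leq\eta/2$, every such $i$ which has not been lost belongs to $F$. Hence $|F|\geq\eta n/3-\eta n/20\geq\eta n/4$.
\end{proof}

Lemma~\ref{lem:drift} can be used only on a proportion of about $1/\log n$ of an orbit segment of length $n$. These proportions have a divergent sum over the scales below, so together they cover a definite part of the orbit.

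\begin{lemma}\label{lem:manyscales}
Let $0<\eta\leq1/10$ and $\eps>0$. There are arbitrarily large $N$ and sets $X_N\subset X$, with $\mu(X_N)\to1$, such that the following holds. For all $x,y\in X_N$ there are $\tau\in\mathrm{Sym}([N])$ with $\|\tau\|\leq2\eps N$ and a union $F\subset[N]$ of at most $\eps N$ intervals such that
\[
|F|\geq\eta N/8\qquad\text{and}\qquad d(T^ix,T^{\tau(i)}y)\leq2\eta\quad\text{for all }i\in F.
\]
\end{lemma}

\begin{proof}
Let $n_0$ be a large power of $2$. Put $n_{k+1}=q_kn_k$, where $q_k$ is the least power of $2$ with $q_k\geq100\,C_0\eta^{-1}\log_2n_k$. For $n_0$ large, Lemma~\ref{lem:drift} applies to every $n_k$, we have $q_k\leq n_k^{1/2}$, and $6\sum_k\omega(n_k)/n_k\leq\eps$ by~\eqref{eq:dini}. Since $\log n_k=O(k\log k)$, the series $\sum_k1/q_k$ diverges. Fix $k_*$ with $\sum_{k<k_*}1/q_k>2$.

Let $N$ be a multiple of $n_{k_*}$. A \emph{$k$-block} is a subinterval of $[N]$ of the form $in_k+[n_k]$. Let $X_N$ be the set of $x$ such that, for every $k\leq k_*$, at least $7/8$ of the $k$-blocks $I$ satisfy $T^{\min I}x\in a_{n_k}Q$. All powers of $T$ are ergodic, so $\mu(X_N)\to1$.

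Fix $x,y\in X_N$. Start with the identity permutation, and declare all $k_*$-blocks \emph{active}. We perform one step for each $k=k_*-1,\dots,0$. Before step $k$, the current permutation translates each active $(k+1)$-block $I$ onto a $(k+1)$-block $I'$. Call $I$ \emph{good} if $T^{\min I}x$ and $T^{\min I'}y$ both lie in $a_{n_{k+1}}Q$. If $I$ is not good, all the $k$-blocks in $I$ become active.

If $I$ is good, let $p,p',r$ be given by Lemma~\ref{lem:tangency} for these two points and $n=n_{k+1}$. Then
\[
n_k^{-3/2}\leq r\leq\frac{\eta}{100\,n_k\log_2n_k}.
\]
Let $l=\lfloor p/n_k\rfloor$, and choose an integer $l'$ with $|(p'-l'n_k)-(p-ln_k)|\leq n_k/2$. Since $p,p'\in[n_{k+1}/4,3n_{k+1}/4]$, both $l$ and $l'$ lie in $[q_k]$. Precompose with the cyclic rotation of $I$ by $(l'-l)n_k$. The $l$-th $k$-block $J$ of $I$ is now translated onto the $l'$-th $k$-block $J'$ of $I'$, and the pair $(T^{\min J}x,T^{\min J'}y)$ satisfies the hypotheses of Lemma~\ref{lem:drift}. Precompose on $J$ with the permutation given by that lemma, add the corresponding set to $F$, and \emph{retire} $J$. The other $k$-blocks in $I$ become active.

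Suppose that the active blocks cover at least half of $[N]$ before step $k$. Then the good ones cover at least a quarter, and step $k$ retires at least $N/(4q_k)$ points. By the choice of $k_*$, at least half of $[N]$ has been retired at the end. Hence $|F|\geq\eta N/8$. By~\ref{P1} and~\ref{P2}, the rotations cost at most $6N\sum_k\omega(n_k)/n_k\leq\eps N$ in total, and the retired blocks cost at most $\eps N$.
\end{proof}

We finish by rematching the remaining part of the orbits, a device familiar from Kakutani equivalence theory~\cite{Kat,ORW}.

\begin{proposition}\label{prop:standard}
Under~\eqref{eq:dini}, every horocycle map is $\omega$-standard.
\end{proposition}

\begin{proof}
Suppose that $\kappa_0=\kappa(T)>0$, and put $\eta=\kappa_0/10$. Let $\eps_1>0$. Choose $m$ and $E$ with $\mu(E)<\eps_1$ such that~\eqref{eq:average} holds with $\kappa=\kappa_0+\eps_1$. Apply Lemma~\ref{lem:manyscales} with $\eps=\eps_1/m$. By the ergodic theorem, we may shrink $X_N$ so that its points satisfy $\sum_{i\in[N]}\one_E(T^ix)\leq\eps_1N$, while keeping $\mu(X_N)\to1$.

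Let $N\geq1/\eps$, let $x,y\in X_N$, and take $\tau$ and $F$ as in the lemma. The set $[N]\setminus F$ splits into $O(\eps N)$ intervals $I$ on each of which $\tau$ is a translation. Here and below, implicit constants depend only on $\omega$. By~\ref{P2} and~\eqref{eq:average},
\begin{align*}
D_N(x,y)&\leq\|\tau\|+2\eta|F|+\sum_ID_{|I|}\big(T^{\min I}x,T^{\tau(\min I)}y\big)\\
&\leq2\eta|F|+\kappa_0(N-|F|)+O(\eps_1N)\\
&\leq\Big(\kappa_0-\frac{(\kappa_0-2\eta)\eta}{8}+O(\eps_1)\Big)N.
\end{align*}
Fix $\eps_1$ so small that the last coefficient is less than $\kappa_0$. Since $\mu(X_N)\to1$, this contradicts the definition of $\kappa(T)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Condition~\eqref{eq:dini} implies that $\omega(t)=o(t)$. Both systems are therefore $\omega$-standard, by Lemma~\ref{lem:rankone} and Proposition~\ref{prop:standard}, and Theorem~\ref{thm:equivalence} applies.
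\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
If $\theta\leq1$, then $\omega_1=O(\omega_\theta)$ and Theorem~\ref{thm:A} applies. If $\theta>1$, then $\omega_\theta$ satisfies the hypothesis of Theorem~\ref{thm:B}. This proves (1).

For (2), take the horocycle maps of a continuum of pairwise non-isometric closed hyperbolic surfaces. Their horocycle flows are loosely Bernoulli of zero entropy~\cite{Rat78}. By~\cite{ORW}, the same is true of the time-one maps, and any two such transformations are evenly Kakutani equivalent. By (1), these maps are pairwise $\omega_2$-integrably orbit equivalent, and hence $L^p$ orbit equivalent for every $p<1$. Again by (1), no two of them are $\omega_1$-integrably orbit equivalent, and $\omega_1$ is sublinear.
\end{proof}

\end{document}
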